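\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\usepackage{indentfirst}

\newenvironment{demo}{\noindent{\bf Proof. }}{\hfill$\square$\medskip}
\newcommand{\re}{\mathbb R}
\newcommand{\hy}{\mathbb H}
\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\oM}{\overline M}
\newcommand{\og}{\overline g}
\newcommand{\sn}{\operatorname{sn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\newtheorem{defi}{Definition}
\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{nota}{Remark}

\begin{document}

\title{Embedded constant mean curvature surfaces of every genus bounded by a circle in a Rotationally Symmetric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equilibria of the volume-preserving mean curvature flow are the surfaces of constant mean curvature. The spherical cap conjecture asserts that, in $\re^3$, a compact embedded one bounded by a circle is a flat disc or a spherical cap. We show that the conjecture is false. More precisely: a) every circle of the Euclidean or the Hyperbolic $3$-space bounds infinitely many compact embedded surfaces of constant mean curvature of each genus $g\ge1$; b) they can be taken arbitrarily close to a round sphere; c) in any $3$-dimensional space with rotational symmetry around an axis, and for each $g\ge 1$, all sufficiently small circles around a given point of the axis bound such a surface of genus $g$.
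\end{abstract}

\section{Introduction and statement of the problem}

Let $X_t:M\to\oM$ be a family of immersions of a compact oriented surface into a Riemannian $3$-manifold, with unit normal $N_t$. We denote by $H_t$ the sum of the principal curvatures, so that the unit sphere of $\re^3$ has $H=2$ for the outer normal, and by $\overline H_t$ the average of $H_t$. The {\it volume-preserving mean curvature flow}
\begin{equation}\label{flow}
\frac{\partial X_t}{\partial t}=(\overline H_t-H_t)\,N_t
\end{equation}
is stationary exactly at the surfaces of constant mean curvature.

Extending work of Athanassenas \cite{Ath}, Cabezas-Rivas and Miquel \cite{CM} studied \eqref{flow} in a class of ambient spaces which contains the Euclidean and the Hyperbolic ones. In dimension three it is the following.

\begin{defi}\label{RSS}
A rotationally symmetric space is the product of an interval, with coordinate $z$, and an open disc, with polar coordinates $(r,\varphi)$, carrying a smooth metric
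$\og=dr^2+f(r)^2dz^2+h(r)^2d\varphi^2$. The line $r=0$ is its axis, and the circles on which $z$ and $r$ are constant are its parallels.
\end{defi}

They flow a hypersurface of revolution whose boundary slides on two totally geodesic walls. Under assumptions on the curvature and the area, they obtain convergence to a hypersurface of revolution with constant mean curvature. The symmetry is a hypothesis there. Before attempting a theory for general embedded initial data, one has to know whether a rotationally symmetric boundary condition forces the embedded equilibria to be of revolution. Between two parallel walls of $\re^3$ it does, by the reflection method of Alexandrov \cite{Al}. For the other natural condition, a fixed boundary, the question is a classical problem already for a single circle.

\medskip
{\bf Setting Circ.} {\it $M$ is a smooth, compact, connected, embedded surface with constant mean curvature $H\neq0$, and its boundary is a circle $C$.}
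\medskip

The {\it spherical cap conjecture} says that, in $\re^3$, every surface in the setting Circ is a spherical cap (cf. \cite{BEMR}, \cite{RR} and the book \cite{Lo}). As far as we know, it has remained open. The closest earlier results are the following, where $C$ is a unit circle in a plane $\Pi$.
\begin{itemize}
\item[{\bf A1.}] $M$ is a cap if it does not meet the part of $\Pi$ outside $C$ (Koiso \cite{Ko}).
\item[{\bf A2.}] $M$ is a cap if it is transverse to $\Pi$ along $C$ (Brito, S\'a Earp, Meeks and Rosenberg \cite{BEMR}; see \cite{NR} for the Hyperbolic space).
\item[{\bf A3.}] $M$ is a cap if $|H|=2$ (Brito and S\'a Earp \cite{BE}), or if it lies in a closed ball of radius $2/|H|$ (Barbosa \cite{Ba}).
\item[{\bf A4.}] If self-intersections are allowed, there are examples of every genus $g\ge3$ (Kapouleas \cite{Ka}).
\end{itemize}

We disprove the conjecture. For every $g\ge1$, we obtain:
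\begin{itemize}
\item[{\bf B1.}] Every circle of $\re^3$ or $\hy^3$ bounds infinitely many non congruent surfaces of genus $g$ in the setting Circ (Theorem \ref{main}).
\item[{\bf B2.}] These surfaces converge to the union of a round sphere through $C$ and a second copy of its small cap, and their mean curvatures converge to that of the sphere (Theorem \ref{main}). In particular, the radius in A3 cannot be enlarged by any fixed factor.
\item[{\bf B3.}] In every rotationally symmetric space, all sufficiently small parallels around a given point of the axis bound a surface of genus $g$ in the setting Circ (Theorem \ref{general}).
\end{itemize}

Thus, in each $3$-dimensional space of \cite{CM}, the flow \eqref{flow} with boundary fixed on a small parallel has embedded stationary solutions which are not of revolution. Our examples have positive genus and say nothing about the companion question for immersed discs (cf. \cite{LM}, \cite{ALP}).

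The construction starts from a sphere through $C$ and an extra copy of its small cap. We cut them along $C$ and glue the large cap alternately to one small cap and to the other. The result is a branched covering of the sphere, bounded by $C$, with all its branch points on the boundary. For a suitable size of the cap it carries a Jacobi field which is positive on one small cap and negative on the other. We bifurcate in the direction of this field. The two sheets move apart, and each branch point opens into a small half of Enneper's surface.

Several ingredients come from elsewhere. Jacobi fields on branched coverings of the sphere were studied, for closed surfaces, by Montiel and Ros \cite{MR} and by Ejiri and Kotani \cite{EK}. The bifurcation argument is that of Crandall and Rabinowitz \cite{CR}. Solving a parametric equation first and adjusting the conformal structure afterwards is the classical procedure for the Plateau problem \cite{Co}. The half of Enneper's surface bounded by a line appears in the works of White \cite{Wh} and P\'erez \cite{Pe}.

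We describe the covering in section \ref{cover} and find the Jacobi field in section \ref{jacobi}. The parametric equation is solved in section \ref{bif}, and section \ref{conf} selects conformal solutions. In section \ref{emb} we show that they are embeddings, which gives B1 and B2. Section \ref{rss} contains the proof of B3.

\section{A branched covering of the sphere bounded by a circle}\label{cover}

Fix an integer $m\ge2$. Let $\zeta$ be the coordinate of the Riemann sphere $\sph$, and put $\varphi=\arg\zeta$, $D=\{|\zeta|\le1\}$ and $D'=\{|\zeta|\ge1\}$. For $0<\alpha\le\pi/2$ we consider on $\sph$ the round metric
\begin{equation}\label{galpha}
g_\alpha=d\theta^2+\sin^2\theta\,d\varphi^2,\qquad \tan\frac\theta2=|\zeta|\tan\frac\alpha2,
\end{equation}
for which $D$ is a cap of radius $\alpha$.

Given $\beta\in\,]-1,1[$, divide the unit circle into $2m$ closed arcs $I_0,\dots,I_{2m-1}$, where $I_j$ has midpoint $\varphi=j\pi/m$ and length $(1+(-1)^j\beta)\pi/m$. Take two copies $D_+$ and $D_-$ of $D$. Glue $D_+$ to $D'$ along the even arcs, and $D_-$ to $D'$ along the odd arcs. We call the result $\Sigma^\beta$.

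The boundary of $\Sigma^\beta$ consists of the odd arcs of $D_+$ and the even arcs of $D_-$, and it projects homeomorphically onto the unit circle. At each of the $2m$ endpoints of the arcs three half discs meet, with total angle $3\pi$. These are the {\it branch points}. The surface is connected and orientable, with Euler characteristic $3-2m$ and one boundary component. Hence its genus is $m-1$.

We write $\Sigma=\Sigma^0$, and $Y_0:\Sigma\to\sph$ for the projection. Let $p$ be the branch point between $I_0$ and $I_1$. Near $Y_0(p)$ we use the coordinate
$$\xi=-i\log\big(\zeta/Y_0(p)\big),$$
in which $D$ is given by $\Im\xi\ge0$. Near $p$ we use the coordinate $w=x+iy$, $y\ge 0$, in which $Y_0$ is $\xi=w^3$. The pieces $D_+$, $D'$, $D_-$ correspond to $\arg w\in[0,\frac\pi3]$, $[\frac\pi3,\frac{2\pi}3]$, $[\frac{2\pi}3,\pi]$. With such charts $\Sigma$ is a compact Riemann surface with smooth boundary, and $Y_0$ is holomorphic. The same applies to $\Sigma^\beta$.

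The dihedral group $G$ generated by $\zeta\mapsto e^{2\pi i/m}\zeta$ and $\zeta\mapsto\bar\zeta$ acts on $\Sigma^\beta$, preserving each of the three pieces. It is simply transitive on the branch points. Its rotations fix the three points over $0$ and $\infty$, so the quotient by the rotations is a disc, by the Riemann--Hurwitz formula.

The surface $\Sigma$ has one more symmetry. The reflection $\varphi\mapsto\pi/m-\varphi$ lifts to an involution $\iota$ which exchanges $D_+$ and $D_-$ and normalizes $G$. Near $p$ it is $w\mapsto-\bar w$.

We shall need a deformation of $Y_0$ with two real parameters $\tau=(\lambda,\mu)$. Let $\chi(|w|)$ be a cutoff function with small support, equal to $1$ in a neighborhood of a half disc $U=\{|w|\le\epsilon_0,\ y\ge0\}$. For small $\tau$, let $Y_\tau:\Sigma\to\sph$ be the $G$-equivariant map given near $p$ by
\begin{equation}\label{Ytau}
\xi=w^3+\chi(|w|)\,(\lambda+\mu w),
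\end{equation}
and equal to $Y_0$ outside the $G$-orbit of the support of $\chi$. It sends $\partial\Sigma$ into the unit circle. Its only critical points are the zeroes of $3w^2+\mu$ in $U$ and their images under $G$.

Choose a second cutoff $\chi_1(|w|)\ge0$, supported in $U$ and positive at $p$. Adding $\chi_1|dw|^2$ and its images under $G$ to $Y_\tau^*g_{\pi/2}$, we get a $G$-invariant Riemannian metric $\gamma_\tau$ on $\Sigma$, smooth in $\tau$. The map $Y_\tau$ is holomorphic for $\gamma_\tau$, and $w$ remains a conformal coordinate near $U$.

\begin{nota}\label{iota}
Conjugation by $\iota$ takes $(Y_\tau,\gamma_\tau)$ with $\tau=(\lambda,\mu)$ to the corresponding pair with $\tau=(-\lambda,\mu)$.
\end{nota}

\begin{nota}\label{beta}
We have $Y_{(\lambda,0)}=\Psi_\lambda\circ Y_0$, where $\Psi_\lambda$ is the $G$-equivariant diffeomorphism of $\sph$ given near $Y_0(p)$ by $\xi\mapsto\xi+\lambda\chi(|\xi|^{1/3})$. It preserves the unit circle and moves the endpoints of the arcs. So the covering $Y_{(\lambda,0)}$ is equivariantly isomorphic to $\Sigma^\beta\to\sph$, with $\beta=2m\lambda/\pi$.
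\end{nota}

\section{A Jacobi field which separates the sheets}\label{jacobi}

The aim of this section is to find the size $\alpha$ of the cap at which the bifurcation takes place. We give $\Sigma^\beta$ the pull-back of $g_\alpha$, and put
$$Q(v)=\int_{\Sigma^\beta}\big(|\nabla v|^2-2v^2\big).$$
By a {\it Jacobi field} for $(\alpha,\beta)$ we mean a $G$-invariant weak solution $v\in H^1_0(\Sigma^\beta)$ of $\Delta v+2v=0$. In the coordinate $w$ this equation reads $v_{xx}+v_{yy}+qv=0$, with $q$ smooth and $q=O(|w|^4)$. Thus $v$ is smooth up to the boundary, and there are real numbers $a$, $b$ such that
\begin{equation}\label{exp}
v=b\,\Im w+a\,\Im w^2+O(|w|^3),\qquad v_w=\frac{b+2aw}{2i}+O(|w|^2).
\end{equation}
We denote by $\psi_\pm$ the restrictions of $v$ to the circles $\partial D_\pm$, and by $\bar\psi_\pm$ their mean values.

\begin{lema}\label{fourier}
Fix $\alpha\in\,]0,\pi/2[$.
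\begin{itemize}
\item[(i)] A Jacobi field with $\bar\psi_+\bar\psi_-\ge0$ vanishes identically.
\item[(ii)] The set of $\beta$ for which there is a nonzero Jacobi field is discrete in $]-1,1[$.
\end{itemize}
\end{lema}
\begin{demo}
The function $\psi_+$ vanishes on the odd arcs, $\psi_-$ vanishes on the even arcs, and the restriction of $v$ to $\partial D'$ is $\psi_++\psi_-$. The $k$-th Fourier component of $v$ is a multiple of
$$(|k|+\cos\theta)\tan^{|k|}\tfrac\theta2\ e^{ik\varphi}\ \text{ on }D_\pm,\qquad (|k|-\cos\theta)\cot^{|k|}\tfrac\theta2\ e^{ik\varphi}\ \text{ on }D'.$$
Only $k\in m\mathbb Z$ occur. For these $k$ the above functions do not vanish at $\theta=\alpha$, so $v$ is determined by $\psi_\pm$.

Write $c=\cos\alpha$ and $s=\sin\alpha$, and let $\psi_\pm^k$ be the Fourier coefficients of $\psi_\pm$. Integrating by parts on each piece,
\begin{align*}
0=\frac{Q(v)}{2\pi}=&\sum_k\Big(|k|-\frac{s^2}{|k|+c}\Big)\big(|\psi_+^k|^2+|\psi_-^k|^2\big)\\
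&+\sum_k\Big(|k|-\frac{s^2}{|k|-c}\Big)|\psi_+^k+\psi_-^k|^2 .
\end{align*}
For $|k|\ge2$ both coefficients are at least $|k|/2$. Separating the terms with $k=0$, we obtain
\begin{equation}\label{ineq}
\frac{2s^2}{c}\,\bar\psi_+\bar\psi_-+\frac{E^2}2\le0,\qquad\text{where } E^2=\sum_k|k|\big(|\psi_+^k|^2+|\psi_-^k|^2\big).
\end{equation}
If $E=0$, then $\psi_\pm$ are constant, hence zero, and $v=0$. This proves (i).

For (ii), we first take $\beta$ close to $-1$, so that the total length $\ell$ of the even arcs is small. The Sobolev inequality on the circle gives $\|\psi_\pm-\bar\psi_\pm\|_{L^4}\le KE$, where $K$ stands for constants independent of $\beta$. As $\psi_-$ vanishes on a set of length $\ell$, we get $|\bar\psi_-|\le K\ell^{-1/4}E$. As $\psi_+$ vanishes on a set of length at least $\pi$, we get $\|\psi_+\|_{L^4}\le KE$, and H\"older's inequality then gives $|\bar\psi_+|\le K\ell^{3/4}E$. Hence $|\bar\psi_+\bar\psi_-|\le K\ell^{1/2}E^2$, and \eqref{ineq} forces $E=0$ when $\ell$ is small.

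Now identify $\Sigma$ with $\Sigma^\beta$ by stretching the longitude, by the factor $1+\beta$ on $R_+=\{\cos m\varphi>0\}$ and by $1-\beta$ on $R_-=\{\cos m\varphi<0\}$. The form $Q$ becomes
$$\sum_\pm\int_{R_\pm}\Big((1\pm\beta)(v_\theta^2-2v^2)+\frac{v_\varphi^2}{(1\pm\beta)\sin^2\theta}\Big).$$
On the $G$-invariant part of $H^1_0(\Sigma)$ this defines a family of Fredholm operators of index zero, analytic in $\beta$. They are invertible for $\beta$ near $-1$, so (ii) follows from the analytic Fredholm theorem.
\end{demo}

\begin{prop}\label{eigen}
There is $\alpha_m\in\,]0,\pi/2[$ such that the Jacobi fields for $(\alpha_m,0)$ are the multiples of a function $u$ with the following properties:
\begin{itemize}
\item[(i)] $u\circ\iota=-u$;
\item[(ii)] in the expansion \eqref{exp} of $u$ we have $b=0$ and $a>0$;
\item[(iii)] the map $(u,Y_0):\Sigma\to\re\times\sph$ is injective.
\end{itemize}
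\end{prop}
\begin{demo}
Consider the connected open set formed by the cap and $m$ lunes,
$$\Omega=\{|\zeta|<1\}\cup\{0<|\zeta|<\infty,\ \cos m\varphi>0\}.$$
Its first Dirichlet eigenvalue $\Lambda(\alpha)$ for $g_\alpha$ is continuous in $\alpha$. For $\alpha=\pi/2$ the set $\Omega$ is strictly larger than a hemisphere, so $\Lambda(\pi/2)<2$.

For $v\in H_0^1(\Omega)$, Wirtinger's inequality on the circles $\theta=$ constant gives $\int_{D'}|\nabla v|^2\ge m^2\int_{D'}v^2$. The Sobolev inequality of the unit sphere gives $\int_Dv^2\le K\,{\rm area}(D)^{1/2}\|v\|_{H^1}^2$. Hence $\liminf_{\alpha\to0}\Lambda(\alpha)\ge m^2>2$. We may therefore choose $\alpha_m\in\,]0,\pi/2[$ with $\Lambda(\alpha_m)=2$.

Let $u>0$ be a first eigenfunction of $\Omega$. It is $G$-invariant. Lift $\Omega$ to $\Sigma$ through the sheet $D_+$. The sets $\Omega$ and $\iota(\Omega)$ are disjoint, and their complement consists of $\partial\Sigma$ and the $2m$ meridians of $D'$ which join the branch points to $\infty$. Extend $u$ by $u\circ\iota=-u$. The reflections in those meridians belong to $\iota G$, so $u$ is odd across each of them and solves the equation there. The point $\infty$ is removable for an $H^1$ solution. Thus $u$ is a Jacobi field satisfying (i).

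Any Jacobi field is the sum of an $\iota$-even one and an $\iota$-odd one. The even one has $\bar\psi_+=\bar\psi_-$, so it is zero by Lemma \ref{fourier}. The odd one vanishes on $\partial\Omega$, so it is a multiple of $u$, because the first eigenvalue is simple.

Near $p$ the set $\Omega$ is the quadrant $x,y>0$. As $u$ vanishes on both axes, $b=0$. In the quadrant $u$ is positive and superharmonic. By Hopf's lemma there is $\kappa>0$ such that $u\ge\kappa\Im w^2$ on a small quarter circle. The maximum principle extends this inequality to the quarter disc, and so $a\ge\kappa$.

Finally, a fibre of $Y_0$ has at most two points. Over the interior of $D$, the function $u$ is positive at one of them and negative at the other. Over the interior of an arc $I_j$, one point lies on $\partial\Sigma$, where $u=0$, and the other lies in $\Omega\cup\iota(\Omega)$, where $u\neq0$. All the remaining fibres are single points. This proves (iii).
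\end{demo}

We also need to know how $Q$ changes when the circle or the branch points move.

\begin{lema}\label{hadamard}
Let $v$ be a Jacobi field with $b=0$, and let $Z$ be a smooth vector field on $\sph$. If $g_\alpha$ is varied with velocity $\mathcal L_Zg_\alpha$, keeping $v$ fixed, then the derivative of $Q(v)$ is
$$-\int_{\partial\Sigma^\beta}|\nabla v|^2\langle Z,\nu\rangle,$$
where $\nu$ is the outer conormal.
\end{lema}
\begin{demo}
The derivative is $\int\langle T,\nabla Z\rangle$, where $T=(|\nabla v|^2-2v^2)g_\alpha-2\,dv\otimes dv$ is divergence free. Remove the points at distance less than $\epsilon$ from the branch points and apply the divergence theorem. On $\partial\Sigma^\beta$ we have $T(Z,\nu)=-|\nabla v|^2\langle Z,\nu\rangle$. The new boundary arcs have length $O(\epsilon)$, and on them $|\nabla v|=O(|w|^{-1})=O(\epsilon^{-1/3})$ because $b=0$. So their contribution tends to zero.
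\end{demo}

By \eqref{galpha}, $\partial_\alpha g_\alpha=\mathcal L_Zg_\alpha$ for $Z=\frac{\sin\theta}{\sin\alpha}\partial_\theta$, which equals $\nu$ along the boundary. Therefore Lemma \ref{hadamard} and Hopf's lemma give, at $\alpha_m$,
\begin{equation}\label{transv}
\partial_\alpha Q(u)=-\int_{\partial\Sigma}|\nabla u|^2<0 .
\end{equation}

\section{Bifurcation for the parametric equation}\label{bif}

Until the end of section \ref{emb}, $\oM$ is $\re^3$ or $\hy^3$, and $\sn d$ means $d$ or $\sinh d$, respectively. Fix a circle $C\subset\oM$ of length $2\pi L$, and orient its axis. For $\alpha\in\,]0,\pi/2[$ there is a point on the axis such that, in polar coordinates $(d,\theta,\varphi)$ centered at it, $C=\{d=R,\ \theta=\alpha\}$. Here $\sn R\,\sin\alpha=L$. We call $S_\alpha$ the sphere $d=R$.

With the radial coordinate $\rho=\int_R^d 1/\sn$, the metric is
\begin{equation}\label{omega}
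\og=e^{2\omega(\rho)}(d\rho^2+g_\alpha),\qquad e^{\omega}=\sn d,\qquad \omega'^2-\omega''=1 .
\end{equation}
In these coordinates $C=\{\rho=0,\ |\zeta|=1\}$ for every $\alpha$, and $S_\alpha$ has mean curvature
\begin{equation}\label{H}
H=2\omega'(0)e^{-\omega(0)}>0 .
\end{equation}
Both $\omega$ and $H$ depend smoothly on $\alpha$. The group $G$ acts on $\oM$ by isometries through the coordinate $\zeta$.

For a map $X=(\rho,Y):(\Sigma,\gamma_\tau)\to\oM$ we consider the equation
\begin{equation}\label{Hsys}
\overline\nabla_xX_x+\overline\nabla_yX_y+H\,X_x\times X_y=0,
\end{equation}
where $x+iy$ is any conformal coordinate. We orient $\oM$ so that the cross product with $\partial_\rho$ is a positive multiple of the complex structure $i$ of $\sph$. A conformal immersion which solves \eqref{Hsys} has constant mean curvature $H$.

Let $J=g_\alpha(iY_x,Y_y)$ be the Jacobian of $Y$. By \eqref{omega}, the two components of \eqref{Hsys} are
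\begin{align}
&\rho_{xx}+\rho_{yy}+\omega'\big(\rho_x^2+\rho_y^2-|Y_x+iY_y|^2\big)+(He^\omega-2\omega')J=0,\label{eqrho}\\
&(\nabla_x-i\nabla_y)(Y_x+iY_y)+2\omega'(\rho_xY_x+\rho_yY_y)+He^\omega\, i(\rho_xY_y-\rho_yY_x)=0,\label{eqY}
\end{align}
where the norm and the connection are those of $g_\alpha$. After division by the conformal factor of $\gamma_\tau$, the left hand sides are globally defined. We impose the boundary conditions
\begin{equation}\label{bc}
\rho=0,\qquad|\zeta\circ Y|=1,\qquad\partial_\nu(\varphi\circ Y)=0\qquad\text{on }\partial\Sigma,
\end{equation}
with $\nu$ the conormal of $\gamma_\tau$. They say that $X(\partial\Sigma)\subset C$ and that $\partial_\nu X$ is orthogonal to $C$.

The map $(0,Y_\tau)$ solves \eqref{eqrho}--\eqref{bc} for every $\alpha$ and $\tau$, and the linearization at it is diagonal. Indeed, $Y_x+iY_y$ vanishes there, and $He^\omega-2\omega'=2\rho+O(\rho^2)$ by \eqref{omega} and \eqref{H}. The coefficients of $\rho_x$ and $\rho_y$ in \eqref{eqY} also vanish there. So a variation $(v,V)$ of $(\rho,Y)$ is sent to
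\begin{equation}\label{lin}
v_{xx}+v_{yy}+2Jv\qquad\text{and}\qquad
\mathcal TV=\Big((\nabla_x-i\nabla_y)(\nabla_xV+i\nabla_yV),\ \partial_\nu\big(d\varphi(V)\big)\Big).
\end{equation}
Here $v=0$ on $\partial\Sigma$, and $V$ is tangent to the unit circle along $\partial\Sigma$. The first operator is $\Delta+2$ for the metric $Y_\tau^*g_\alpha$, multiplied by $J$.

From now on all maps and sections are $G$-equivariant. The unknowns are of class $C^{2,1/2}$, the equations take values in $C^{0,1/2}$, and the last condition in \eqref{bc} takes values in $C^{1,1/2}(\partial\Sigma)$.

\begin{lema}\label{tang}
For $(\alpha,\tau)$ near $(\alpha_m,0)$, the operator $\mathcal T$ is an isomorphism.
\end{lema}
\begin{demo}
It is enough to consider $(\alpha_m,0)$. Away from the three points over $0$ and $\infty$, write $V=\eta\,\zeta\partial_\zeta$ with $\eta$ a complex function. Then
$$\mathcal DV:=\nabla_xV+i\nabla_yV=(\eta_x+i\eta_y)\,\zeta\partial_\zeta.$$
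The principal part of $\mathcal T$ is the Laplacian, with a Dirichlet condition for $\Re\eta$ and a Neumann condition for $\Im\eta$. So the problem is elliptic.

Suppose that $V$ satisfies both conditions, and take a coordinate in which the boundary is $y=0$. There $\Re(\eta_x+i\eta_y)=0$. Hence $\langle\mathcal DV,iV'\rangle=0$ on the boundary for every $V'$ tangent to the circle. This is the boundary term in the integration by parts, and so
$$\int\big\langle(\nabla_x-i\nabla_y)\mathcal DV,V'\big\rangle\,dx\,dy=-\int\langle\mathcal DV,\mathcal DV'\rangle\,dx\,dy .$$
The problem is thus self-adjoint. As it commutes with $G$, it only remains to prove injectivity.

If $\mathcal TV=0$, then $\mathcal DV=0$. So $\eta$ is meromorphic, with at most simple poles at the three points. It is invariant under a rotation of order $m\ge2$ around each of them, which excludes the poles. Since $\Re\eta=0$ on $\partial\Sigma$, the function $\eta$ is an imaginary constant. Equivariance under the reflections of $G$ gives $\eta=0$.
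\end{demo}

\begin{prop}\label{branch}
For $(t,\tau)$ near $0$ there are a number $\alpha(t,\tau)$ and a solution $X_{t,\tau}=(\rho,Y)$ of \eqref{eqrho}--\eqref{bc} for $\alpha(t,\tau)$ and $\gamma_\tau$, both smooth in $(t,\tau)$, such that
\begin{equation}\label{orders}
\rho=t\,u_\tau+O(t^2),\qquad Y=Y_\tau+O(t^2)\qquad\text{in }C^{2,1/2}.
\end{equation}
Here $(\alpha(0,\tau),u_\tau)$ is the only pair near $(\alpha_m,u)$ for which $u_\tau$ is in the kernel of the first operator in \eqref{lin} and $u_\tau-u$ is orthogonal to $u$ in $L^2(\gamma_0)$.
\end{prop}
\begin{demo}
Write $Y=\exp_{Y_0}V$ and $Y_\tau=\exp_{Y_0}V_\tau$, using the metric $g_{\pi/2}$, for which the unit circle is a geodesic. The first two conditions in \eqref{bc} are then linear, and we include them in the definition of the space of unknowns. Let $F(\alpha,\tau,\rho,V)$ consist of the left hand sides of \eqref{eqrho}, of \eqref{eqY} (parallel transported back to $Y_0$) and of the last condition in \eqref{bc}. It is a smooth map between Banach spaces, and $F(\alpha,\tau,0,V_\tau)=0$. Therefore
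\begin{equation}\label{calF}
\mathcal F(t,\tau;\alpha,v,W)=\frac1t\,F\big(\alpha,\tau,t(u+v),V_\tau+tW\big),\qquad v\perp u,
\end{equation}
extends smoothly to $t=0$, where it is given by the linearization \eqref{lin}. It vanishes at $(0,0;\alpha_m,0,0)$.

At this point its differential with respect to $(\alpha,v,W)$ is
$$(\dot\alpha,\dot v,\dot W)\longmapsto\big(\dot v_{xx}+\dot v_{yy}+2J\dot v+2\dot\alpha\,(\partial_\alpha J)\,u,\ \ \mathcal T\dot W\big).$$
By Proposition \ref{eigen}, the terms in $\dot v$ define an isomorphism onto the functions orthogonal to $u$. The term in $\dot\alpha$ is not orthogonal to $u$, because $2\int(\partial_\alpha J)u^2\,dx\,dy=-\partial_\alpha Q(u)>0$ by \eqref{transv}. Together with Lemma \ref{tang}, this shows that the differential is an isomorphism.

The implicit function theorem now gives $(\alpha,v,W)$ as smooth functions of $(t,\tau)$. For $t=0$ the equations decouple, and Lemma \ref{tang} gives $W=0$. Hence $W=O(t)$, and \eqref{orders} holds with $u_\tau=u+v(0,\tau)$.
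\end{demo}

By Schauder theory, the maps $X_{t,\tau}$ are smooth up to the boundary.

\section{Choice of the conformal structure}\label{conf}

In this section we use the two parameters in $\tau$ to make $X=X_{t,\tau}$ conformal. The obstruction is the quadratic differential given in any conformal coordinate $w$ by
$$\Phi\,dw^2=t^{-2}\,\og(X_w,X_w)\,dw^2 .$$
It is holomorphic, because by \eqref{Hsys} the vector $\overline\nabla_{\bar w}X_w$ is orthogonal to $X_w$. It is real along $\partial\Sigma$, by \eqref{bc}. The rotations of $G$ preserve it and the reflections conjugate it. By \eqref{orders} it extends smoothly to $t=0$, with the same properties.

On $U$ we write $\xi$ for $\xi\circ Y$, and $g_\alpha=\sigma|d\xi|^2$. Then
\begin{equation}\label{Phi}
\Phi=e^{2\omega}\big(P^2+\xi_w\,S\big),\qquad P=\frac{\rho_w}t,\qquad S=\frac{\sigma\,\overline{\xi_{\bar w}}}{t^2}.
\end{equation}
By \eqref{orders}, $P$ and $S$ are smooth functions of $(t,\tau)$ with values in $C^1(U)$, also at $t=0$.

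Extend $\Phi$ to $|w|\le\epsilon_0$ by Schwarz reflection. The remainder of its division by $3w^2+\mu$ is
$$A+Bw=\frac1{2\pi i}\oint_{|s|=\epsilon_0}\frac{3(s+w)}{3s^2+\mu}\,\Phi(s)\,ds .$$
The coefficients $A(t,\tau)$ and $B(t,\tau)$ are real and smooth.

\begin{lema}\label{vanish}
If $A=B=0$, then $\Phi$ vanishes on all of $\Sigma$.
\end{lema}
\begin{demo}
The form $dY_\tau/(iY_\tau)$ is meromorphic, real along $\partial\Sigma$ and invariant under the rotations. On $U$ it equals $(3w^2+\mu)\,dw$, and it has no zeroes outside the $G$-orbit of $U$. So the quotient of $\Phi\,dw^2$ by this form is a holomorphic $1$-form, real along $\partial\Sigma$ and invariant under the rotations. It is exact, because the quotient of $\Sigma$ by the rotations is a disc. The imaginary part of a primitive is harmonic, and it is constant on the connected boundary. Hence the primitive is constant.
\end{demo}

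Let $a(\lambda)$ and $b(\lambda)$ be the coefficients in the expansion \eqref{exp} of $u_{(\lambda,0)}$, which is a Jacobi field by Remark \ref{beta}. We know that $a(0)>0$ and $b(0)=0$.

\begin{lema}\label{bodd}
The function $b$ is odd, and it does not vanish identically in any neighborhood of $0$.
\end{lema}
\begin{demo}
Remark \ref{iota} and the uniqueness in Proposition \ref{branch} give $u_{(-\lambda,0)}=-u_{(\lambda,0)}\circ\iota$. As $\Im w$ is invariant under $\iota$, the function $b$ is odd.

Suppose that $b=0$ near $0$. Put $\alpha(\lambda)=\alpha(0,(\lambda,0))$, and let $Q_{\alpha,\lambda}$ be the form $Q$ for the metric $Y_0^*\Psi_\lambda^*g_\alpha$. We differentiate the identity $Q_{\alpha(\lambda),\lambda}(u_{(\lambda,0)})=0$. Since $u_{(\lambda,0)}$ is in the kernel of the form, its own derivative does not contribute, and
$$\alpha'(\lambda)\,\partial_\alpha Q+\partial_\lambda Q=0 .$$
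The field $(\partial_\lambda\Psi_\lambda)\circ\Psi_\lambda^{-1}$ is tangent to the unit circle, so $\partial_\lambda Q=0$ by Lemma \ref{hadamard}. By \eqref{transv}, $\partial_\alpha Q\neq0$ for small $\lambda$. Hence $\alpha(\lambda)=\alpha_m$ near $0$. By Remark \ref{beta}, there is then a nonzero Jacobi field for $(\alpha_m,\beta)$ for every small $\beta$. This contradicts Lemma \ref{fourier}.
\end{demo}

\begin{prop}\label{conformal}
Every neighborhood of the origin contains an arc
$$\Gamma=\{(t,\lambda,\mu(\lambda)):|\lambda|\le\lambda_*\},\qquad\text{with $t>0$ fixed},$$
such that $A=0$ and $\partial_\mu A\neq0$ on $\Gamma$, and $B$ has opposite signs at its two ends. In particular, $X_{t,\tau}$ is conformal at some point of $\Gamma$.
\end{prop}
\begin{demo}
For $t=0$, formula \eqref{Phi} becomes
\begin{equation}\label{Phi0}
\Phi=e^{2\omega(0)}\Big((u_\tau)_w^2+(3w^2+\mu)S\Big).
\end{equation}
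When $\mu=0$, the remainder $A+Bw$ is the first order Taylor polynomial of $\Phi$. So \eqref{exp} gives
\begin{equation}\label{AB}
A(0,\lambda,0)=-\tfrac14e^{2\omega(0)}b(\lambda)^2,\qquad B(0,\lambda,0)=-e^{2\omega(0)}a(\lambda)b(\lambda).
\end{equation}

Next take $\tau=(0,-3\epsilon^2)$ and evaluate \eqref{Phi0} at the zeroes $w=\pm\epsilon$ of $3w^2+\mu$. Since $u_\tau-u=O(\epsilon^2)$ in $C^1$, we have $(u_\tau)_w(\pm\epsilon)=\mp i\,a(0)\epsilon+O(\epsilon^2)$. Hence
$$A\pm B\epsilon=-e^{2\omega(0)}a(0)^2\epsilon^2+O(\epsilon^3).$$
Adding the two identities and letting $\epsilon\to0$, we find $\partial_\mu A=\frac13e^{2\omega(0)}a(0)^2\neq0$ at the origin.

Thus, near the origin, the set $A=0$ is the graph of a smooth function $\mu(t,\lambda)$. By \eqref{AB}, $\mu(0,\lambda)=O(b(\lambda)^2)$, and then
$$B\big(0,\lambda,\mu(0,\lambda)\big)=-e^{2\omega(0)}a(\lambda)b(\lambda)+O\big(b(\lambda)^2\big).$$
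By Lemma \ref{bodd} there are arbitrarily small $\lambda_*>0$ for which this expression has opposite signs at $\lambda_*$ and $-\lambda_*$. Once $\lambda_*$ is fixed, the signs persist for all small $t>0$. The last assertion follows from the intermediate value theorem and Lemma \ref{vanish}.
\end{demo}

\section{The conformal solutions are embeddings}\label{emb}

Away from the branch points, the sheets are kept apart by $u$. Near a branch point the model is the family
$$\mathcal E_\delta(w)=\big(w^3+3\delta^2\bar w,\ \Im w^2\big)\in\mathbb C\times\re,\qquad\Im w\ge0,\quad\delta\ge0 .$$
For $\delta>0$ this is half of Enneper's surface, up to a dilation of the last coordinate.

\begin{lema}\label{enneper}
Each map $\mathcal E_\delta$ is injective. Its differential at $w$ is injective unless $w=0$ and $\delta=0$.
\end{lema}
\begin{demo}
In real coordinates,
$$\mathcal E_\delta=\big(x^3-3xy^2+3\delta^2x,\ \ 3x^2y-y^3-3\delta^2y,\ \ 2xy\big).$$
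On a level set $xy=k\neq0$, the second coordinate is $3k^2/y-y^3-3\delta^2y$, which is strictly decreasing in $y>0$. The level set $xy=0$ consists of the line $y=0$ and the ray $x=0$, $y>0$. On the line, the second coordinate vanishes and the first is strictly increasing. On the ray, the second coordinate is negative and strictly decreasing. This proves the injectivity.

If $w\neq0$, the kernel of $d\Im w^2$ is spanned by $\bar w$, and the differential of $w^3+3\delta^2\bar w$ sends this vector to $3w(|w|^2+\delta^2)\neq0$. If $w=0$, that differential is $3\delta^2d\bar w$.
\end{demo}

\begin{prop}\label{embed}
There is a neighborhood $\mathcal N$ of the origin such that, if $(t,\tau)\in\mathcal N$, $t>0$ and $X_{t,\tau}$ is conformal, then $X_{t,\tau}$ is an embedding.
\end{prop}
\begin{demo}
Let $X_k=(\rho_k,Y_k)$ be conformal solutions with $(t_k,\tau_k)\to0$ and $t_k>0$. We have to show that $X_k$ is an embedding for large $k$. We write $a=a(0)$.

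\smallskip
{\it Step 1: the derivatives near $p$.} The functions in \eqref{Phi} satisfy
\begin{equation}\label{key}
P_k^2+(\xi_k)_w\,S_k=0 .
\end{equation}
In $C^1(U)$ we have $P_k\to u_w$, $(\xi_k)_w\to3w^2$ and $S_k\to S_\infty$ for some $S_\infty$. Passing to the limit in \eqref{key} and using $u_w=-iaw+O(|w|^2)$, we get
$$S_\infty(0)=a^2/3>0.$$
So, for large $k$, $(\xi_k)_{\bar w}$ has no zeroes in a fixed neighborhood of $p$. Being conformal, $X_k$ is an immersion there. Outside the $G$-orbit of this neighborhood, $Y_k$ is $C^1$-close to the immersion $Y_0$. Hence $X_k$ is an immersion of $\Sigma$.

On the real axis $\rho_k=0$, so $P_k$ is purely imaginary. As $\Im u_w$ changes sign at $0$, the function $P_k$ has a real zero $w_k\to0$. From now on we translate the coordinate $w$, for each $k$, so that $w_k=0$. Let $o(1)$ denote quantities which tend to zero as $k\to\infty$ and $w\to0$. The $C^1$ convergence gives $P_k=-iaw+o(1)|w|$. Then, by \eqref{Phi} and \eqref{key},
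\begin{equation}\label{ders}
\frac{(\rho_k)_w}{a\,t_k}=-iw+o(1)|w|,\qquad(\xi_k)_w=3w^2+o(1)|w|^2,\qquad(\xi_k)_{\bar w}=3\delta_k^2\,(1+o(1)).
\end{equation}
Here $\delta_k=a\,t_k/(3\sin\alpha_m)$, and we have used that $\sigma=\sin^2\theta$.

\smallskip
{\it Step 2: double points can only accumulate at a branch point.} Suppose that, along a subsequence, $X_k(q_k)=X_k(q_k')$ with $q_k\neq q_k'$. We may assume that $q_k\to q$ and $q_k'\to q'$. By \eqref{orders}, $(\rho_k/t_k,Y_k)$ converges uniformly to $(u,Y_0)$. This map is injective by Proposition \ref{eigen}, so $q=q'$.

If $q$ were not a branch point, then $dY_0(q)$ would be injective. By $C^1$ convergence, the maps $Y_k$ would be injective in a fixed neighborhood of $q$, which is not the case. So $q$ is a branch point and, using $G$, we may assume that $q=p$.

\smallskip
{\it Step 3: rescaling.} Regard $q_k$ and $q_k'$ as values of the translated coordinate, and put $r_k=\max\{|q_k|,|q_k'|,\delta_k\}$, which tends to zero. Along a subsequence,
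$$q_k/r_k\to\hat q,\qquad q_k'/r_k\to\hat q',\qquad\delta_k/r_k\to\delta,\qquad\max\{|\hat q|,|\hat q'|,\delta\}=1 .$$
The maps
$$w\longmapsto\left(\frac{\xi_k(r_kw)-\xi_k(0)}{r_k^3},\ \frac{\rho_k(r_kw)}{a\,t_k\,r_k^2}\right)$$
vanish at $0$. By \eqref{ders} they converge to $\mathcal E_\delta$ in $C^1$ on the closed unit half disc. They take equal values at $q_k/r_k$ and $q_k'/r_k$, so Lemma \ref{enneper} gives $\hat q=\hat q'$.

Since $(\hat q,\delta)\neq(0,0)$, the differential of $\mathcal E_\delta$ at $\hat q$ is injective. The rescaled maps are then injective in a fixed convex neighborhood of $\hat q$ in the half disc, for large $k$. This contradicts $q_k\neq q_k'$.
\end{demo}

\begin{teor}\label{main}
Let $C$ be a circle in $\re^3$ or in $\hy^3$, and let $g\ge1$. There are infinitely many pairwise non congruent smooth, compact, connected, orientable, embedded surfaces of genus $g$ with nonzero constant mean curvature and boundary $C$.

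They are invariant under a dihedral group of order $2(g+1)$. Suitably parametrized, they converge in $C^2$ to a branched covering of a round sphere through $C$, with two sheets over the small cap and one over the large cap. Their mean curvatures converge to that of the sphere.
\end{teor}
\begin{demo}
Take $m=g+1$. Propositions \ref{conformal} and \ref{embed} provide a sequence $(t_k,\tau_k)\to0$ such that each $X_k=X_{t_k,\tau_k}$ is a conformal embedding of $\Sigma$. By \eqref{Hsys}, its image has the constant mean curvature \eqref{H}. By \eqref{bc}, $X_k$ embeds the circle $\partial\Sigma$ into $C$, hence onto $C$. The symmetry and the convergence follow from Proposition \ref{branch}.

If infinitely many of these surfaces were congruent to a single one, that one would lie arbitrarily close to spheres congruent to $S_{\alpha_m}$, and therefore on a sphere. This is impossible for an embedded surface of positive genus. So a subsequence consists of pairwise non congruent surfaces.
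\end{demo}

\begin{nota}
Along the real axis, $\partial_y\mathcal E_\delta=(0,3x^2-3\delta^2,2x)$ makes a complete turn when $\delta>0$. So the surfaces twist around $C$ near each branch point, and become tangent there to the plane of $C$. This is how they escape A1 and A2.
\end{nota}

\section{Small parallels in a general rotationally symmetric space}\label{rss}

The surfaces were obtained from the implicit function theorem and a change of sign. Both survive a small symmetric perturbation of the ambient metric, and this yields B3.

\begin{teor}\label{general}
Let $(\oM,\og)$ be as in Definition \ref{RSS}, let $z_0$ be an interior point of the axis, and let $g\ge1$. For every sufficiently small $\epsilon>0$, the parallel $\{z=z_0,\ r=\epsilon\}$ bounds a smooth, compact, connected, embedded surface of genus $g$ with nonzero constant mean curvature.
\end{teor}
\begin{demo}
After an affine change of $z$ we may assume that $z_0=0$ and $f(0)=1$. In the coordinates $\mathbf x=(r\cos\varphi,r\sin\varphi,z)$, the metric is then Euclidean at the origin. Let $\og_\epsilon$ be the metric with coefficients $\og_{ij}(\epsilon\mathbf x)$. On a fixed large ball it is smooth in $\epsilon$ and invariant under $G$. It is Euclidean for $\epsilon=0$. For $\epsilon>0$ it is homothetic to $\og$, and the parallel corresponds to the unit circle $C$ of the plane $z=0$.

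Apply the previous sections to $C\subset\re^3$, with $m=g+1$, and fix an arc $\Gamma\subset\mathcal N$ as in Proposition \ref{conformal}. We take $\Gamma$ so close to the origin that the differential of $\mathcal F$ with respect to $(\alpha,v,W)$ is invertible at the corresponding solutions.

Now write \eqref{Hsys} for the metric $\og_\epsilon$. We keep the Euclidean coordinates $(\rho,\zeta)$, the constant $H=2\sin\alpha$ and the conditions \eqref{bc}. As $t>0$ is fixed, \eqref{calF} defines a map which depends smoothly on $\epsilon$. The implicit function theorem gives equivariant solutions $X^\epsilon_{t,\tau}$, smooth in $(\epsilon,\tau)$, for small $\epsilon$ and for $(t,\tau)$ near the compact set $\Gamma$.

Define $\Phi$ for these solutions using $\og_\epsilon$. It is holomorphic and symmetric, as before. It is also real along $\partial\Sigma$: the field $\partial_\varphi$ is $\og_\epsilon$-orthogonal to the half planes $\varphi=$ constant, so \eqref{bc} still says that $\partial_\nu X$ is orthogonal to $C$. Hence Lemma \ref{vanish} applies to the corresponding coefficients $A^\epsilon$ and $B^\epsilon$.

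These coefficients converge to $A$ and $B$ in $C^1$ as $\epsilon\to0$. So, for small $\epsilon$, $A^\epsilon$ vanishes on an arc close to $\Gamma$, and $B^\epsilon$ changes sign on that arc. This gives $\tau_\epsilon$ such that $X^\epsilon_{t,\tau_\epsilon}$ is conformal for $\og_\epsilon$.

Every sequence $\epsilon\to0$ has a subsequence along which these maps converge in $C^2$ to a conformal map $X_{t,\tau}$ with $(t,\tau)\in\Gamma$. The limit is an embedding, by Proposition \ref{embed}. Since embeddings of $\Sigma$ form an open set in $C^1$, the map $X^\epsilon_{t,\tau_\epsilon}$ is an embedding for all small $\epsilon$. Scaling back, we obtain the required surface.
\end{demo}

\end{document}
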